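\documentclass{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist{nosep}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\renewcommand\O{\mathcal{O}}
\newcommand\m{\mathfrak{m}}
\newcommand\n{\mathfrak{n}}
\newcommand\R{\mathcal{R}}
\newcommand\E{\mathcal{E}}
\newcommand\D{\mathcal{D}}
\newcommand\RV{\mathrm{RV}}
\newcommand\rv{\mathrm{rv}}
\newcommand\acl{\mathrm{acl}}
\newcommand\dcl{\mathrm{dcl}}
\newcommand\Int{\mathrm{int}}
\newcommand\Aut{\mathrm{Aut}}
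\newcommand\Der{\mathrm{Der}}
\newcommand\tp{\mathrm{tp}}
\newcommand\id{\mathrm{id}}
\newcommand\Qq{\mathbb{Q}}
\newcommand\eq[1]{#1^{\mathrm{eq}}}
\newcommand\cl[1]{\langle #1\rangle}
\newcommand\code[1]{\ulcorner #1\urcorner}

\title{Imaginaries in Hensel minimal fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the imaginaries of every Hensel minimal valued field of
characteristic zero, relative to its leading terms. The value group, the residue
field and the residue characteristic are arbitrary, and analytic structure is
allowed. Over the leading terms, every imaginary is a leaf of a definable
foliation. Up to sets internal to the leading terms, a foliation is determined
by a definable family of modules of tangent vectors. The main step is a Jacobian
criterion for imaginaries.
\end{abstract}

\section{Introduction}

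The Ax--Kochen--Ershov theorem and the relative quantifier eliminations that
refine it \cite{Bas,Fle} reduce the definable sets of a henselian valued field
of characteristic zero to its leading terms. This reduction survives the
addition of many non-algebraic functions. The axiom behind it is \emph{Hensel
minimality}, introduced by Cluckers, Halupczok and Rideau-Kikuchi \cite{CHR} and
extended with Vermeulen to mixed characteristic \cite{CHRV}. Here the term always
means $1$-h-minimality. It holds in all henselian fields of characteristic zero,
in their expansions by analytic structure \cite{CL} (such as $\Qq_p$,
$\mathbb{C}_p$ and $\mathbb{C}((t))$ with their subanalytic sets) and in power
bounded $T$-convex fields. It is preserved when structure is added to the leading
terms.

Our aim is to obtain such a reduction for \emph{imaginaries}, that is, for the
classes of definable equivalence relations, in all Hensel minimal fields.

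Much is known when the definable functions are algebraic. Haskell, Hrushovski and
Macpherson \cite{HHM06} coded the imaginaries of algebraically closed valued
fields by lattices and their reductions, the geometric sorts. Real closed and
$p$-adically closed fields followed \cite{Mel,HMR}. Hils and Rideau-Kikuchi
\cite{HR} and Vicar\'ia \cite{Vic} then treated general residue fields and more
general value groups. Our starting point is the theorem of Rideau-Kikuchi and
Vicar\'ia \cite{RKV} that unifies these last two works. In equicharacteristic
zero, under hypotheses on the value group, it says that imaginaries come from the
field, from definable modules, and from the residue field and the value group.

Beyond the algebraic case this description is false. It was shown in
\cite{HHM13} that the geometric sorts do not suffice for algebraically closed,
real closed or $p$-adically closed valued fields with analytic structure, and
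the problem of describing the missing imaginaries was raised there. We know of no
published solution, even for one of these three theories. Work on interpretable
sets in such structures, for instance \cite{HHP}, has had to proceed without one.

\subsection{Obstructions arising from definable functions}\label{intro flow}

Let $K$ be a saturated Hensel minimal field, with valuation ring $\O$ and maximal
ideal $\m$. Suppose for a moment that $K$ has residue characteristic zero and
that the series in $\Qq[x][[s]]$ are part of its analytic structure. A polynomial
vector field $\theta$ on $K^n$ with rational coefficients has a flow
$\Phi(x,s)$, which is a definable action of $(\m,+)$ on $\O^n$. Its orbits are
imaginaries. For $\theta=\partial/\partial x+y\,\partial/\partial y$ one finds
the cosets of the graph of the exponential, which are the counterexample of
\cite{HHM13}. A classification must therefore make room for differential
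equations. This leads to the following notions.

\begin{definition}\label{def box}
\begin{enumerate}
\item An \emph{almost module} is a definable subgroup $H\leq (K,+)$ such that
$\m_rH\subseteq H$ for some $r\geq1$, where $\m_r=r!\,\m^r$.
\item A non-empty definable set $Y\subseteq K^n$ is a \emph{box} if there are
almost modules $H_1,\dots,H_n$ such that every fiber of $\pi_{\leq i}(Y)\to
\pi_{<i}(Y)$ is a coset of $H_i$. Here $\pi_{\leq i}$ and $\pi_{<i}$ are the
coordinate projections.
\item A \emph{foliation} is a $\emptyset$-definable equivalence relation whose
classes, the \emph{leaves}, are boxes.
\item A \emph{distribution} on $X\subseteq K^n$ is a $\emptyset$-definable family
$(\D_a)_{a\in X}$ of $\O$-submodules of $K^n$.
\end{enumerate}
\end{definition}

Thus a distribution is a definable map to the codes of modules, which are the
imaginaries already met in the algebraic case.

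\subsection{Obstructions arising from the leading terms}

Let $\rv_r:K\to\RV_r=K^\times/(1+\m_r)\cup\{0\}$ be the leading term maps and let
$\R$ be the union of the sorts $\RV_r$. In equicharacteristic zero with dense
value group, they are all equal to the usual $\RV$. Hensel minimality allows
arbitrary structure on $\RV$. Its imaginaries must therefore be taken as given,
and so must their twisted forms, such as the quotients of the spaces $M/\m M$
that appear in \cite{HR,RKV}. We call an interpretable set \emph{$\R$-internal}
if it is the image of a subset of some $\RV_r^k$ under a map definable with
parameters.

Neglecting such sets has a linear counterpart. Let $f=(f_\xi)_\xi$ be a
$\emptyset$-definable family of functions $K^n\to K$, where $\xi$ ranges over a
power of $K/(1+m\m)$ for some integer $m\geq 1$. We set
\[\Lambda^f_a=\{u\in K^n: df_\xi(a)u\in f_\xi(a)\O\text{ whenever $f_\xi$ is
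differentiable at $a$}\}.\]

\begin{definition}\label{def compare}
Let $X\subseteq K^n$ be $\emptyset$-definable.
\begin{enumerate}
\item For $\emptyset$-definable equivalence relations on $X$, we write
$\E\preceq\E'$ if the $\E'$-classes that meet any given $\E$-class form an
$\R$-internal set.
\item For distributions on $X$, we write $\D\preceq\D'$ if there are $r$ and $f$
such that $\m_r(\D_a\cap\Lambda^f_a)\subseteq\D'_a$ for all $a\in X$.
\end{enumerate}
\end{definition}

\subsection{A differential classification of imaginaries}

The following results hold in every Hensel minimal field of characteristic zero.
The first is a normal form.

\begin{theorem*}[Theorem~\ref{EI}]
Every imaginary is interdefinable over $\R$ with a leaf of a foliation. More
precisely, for every $\emptyset$-definable equivalence relation $\E$ on
$X\subseteq K^n$ there is a $\emptyset$-definable map $\chi:X\to\eq{\R}$ such that
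``$a\E b$ and $\chi(a)=\chi(b)$'' is a foliation.
\end{theorem*}

The second, which is the main one, provides a complete linear invariant.

\begin{theorem*}[Theorems~\ref{distribution} and~\ref{compare}]
Every $\emptyset$-definable equivalence relation $\E$ on $X\subseteq K^n$ has a
tangent distribution $\D^\E$, and
\[\E\preceq\E'\quad\text{if and only if}\quad\D^\E\preceq\D^{\E'}.\]
\end{theorem*}

It rests on an extension to imaginaries of the classical fact that, in
characteristic zero, an element is algebraic over a subfield exactly when it is
killed by all derivations that kill the subfield. Let $\n=\bigcap_r\m_r$. We
consider derivations that obey the chain rule for definable functions, and we
call them \emph{contracting} if $\partial c\in c\n$ for all $c$. Such a derivation
\emph{kills} an imaginary if it has a contracting extension that vanishes on some
representative of that imaginary.

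\begin{theorem*}[Proposition~\ref{kill} and Theorem~\ref{jacobian}]
Let $F=K\cap\acl(F)$ be small and let $e,e_1,\dots,e_k\in\dcl(F)$ be imaginaries.
Then $e$ lies in an $\R$-internal set definable over $e_1,\dots,e_k$ if and only
if every contracting derivation $F\to K$ that kills each $e_j$ also kills $e$.
\end{theorem*}

We draw several consequences. An $\R$-internal family of $\R$-internal sets is
$\R$-internal (Corollary~\ref{transitive}). Among finitely many imaginaries
definable over a point of $K^n$, some $n$ determine the others up to
$\R$-internal sets (Corollary~\ref{helly}). In a henselian field with no
structure beyond that on its leading terms, the leaves can be replaced by
modules, again up to $\R$-internal sets (Theorem~\ref{algebraic}). Finally, if
the value group is stably embedded, the interpretable sets orthogonal to it are
internal to a residue ring (Corollary~\ref{orthogonal}). This extends the
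characterization of residual internality by orthogonality that closes \cite{RKV}.

\begin{remark}
The classification is relative: the $\R$-internal sets are not analysed further.
For the fields that it covers, \cite{RKV} is more precise on this point, and it
does not name elements of $\R$. Also, which distributions are tangent to a
foliation depends on which differential equations have definable solutions. We
do not give an algebraic test for this.
\end{remark}

\subsection{Sketch of the proof}

There are two steps. The first is an extension theorem
(Proposition~\ref{extend}): when an element $x$ is adjoined to a field with a
contracting derivation, contraction only needs to be checked on the elements
$x-c$. This is where the one-variable analysis of Hensel minimal fields is used.

The second step shows that a derivation which kills two imaginaries kills the
pair. Geometrically, this is a uniqueness theorem for differential equations. We
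prove it without estimates on their solutions, by amalgamation
(Lemma~\ref{amalgam}): if a derivation can be made to vanish on one
representative of an imaginary, then it can be made to vanish on every
sufficiently generic one. The Jacobian criterion then reduces to a comparison of
radii of balls, one variable at a time.

Several ingredients have precedents. Contractive derivations were studied by
Scanlon \cite{Sca}, and they are dual to the logarithmic differentials behind
Temkin's K\"ahler seminorm \cite{Tem}. Derivations compatible with a class of
functions were used by Wilkie \cite{Wil} to describe a closure operator on field
elements, and by Fornasiero and Kaplan \cite{FK} in o-minimal fields. Lifting
imaginaries through generic points of balls is a basic technique of
\cite{HR,RKV}. Our boxes are variants of the twisted boxes of \cite{CHR} that need
no centers.

\subsection{Overview of the paper}

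Section~\ref{prelim} recalls what we need about Hensel minimality.
Section~\ref{derivations} proves the extension theorem and
Section~\ref{generic} the amalgamation lemma. The Jacobian criterion and the
classification by distributions are in Section~\ref{criterion}.
Section~\ref{eliminating} contains the normal form and the last two applications.

\section{Preliminaries}\label{prelim}

\subsection{Model theoretic preliminaries}

We fix a complete $1$-h-minimal theory of non-trivially valued fields of
characteristic zero, in a one-sorted language, and a saturated model $K$ of large
regular cardinality. As usual, there is no harm in assuming that such a model
exists. A set is \emph{small} if it has smaller cardinality. The valuation is
$v:K\to\Gamma\cup\{\infty\}$.

Types, $\dcl$ and $\acl$ are taken in $\eq{K}$, and $A$, $B$ denote small subsets
of $\eq{K}$. Definable sets may involve parameters, and type-definable sets are
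intersections of a small number of them. We write $\code{X}$ for a code of $X$,
$a\equiv_Aa'$ for equality of types over $A$, and $\eq{\R}$ for $\dcl(\R)$. By
compactness, an interpretable set is $\R$-internal if and only if it is contained
in $\dcl(A\R)$ for some $A$. Naming elements of $K$ preserves Hensel minimality,
so the results stated over $\emptyset$ hold over any set of field parameters.

A \emph{module} is an $\O$-submodule of some $K^n$. The submodules of $K$ are
totally ordered, and each is preserved by any automorphism that fixes $\Gamma$.
Among $n+1$ vectors of $K^n$, one is an $\O$-linear combination of the others:
divide a linear relation by a coefficient of least valuation. Hence
\begin{equation}\label{cara}
\text{each element of the $\O$-span of $S\subseteq K^n$ is a combination of at
most $n$ elements of $S$.}
\end{equation}
In particular, the span of a definable set is definable.

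\begin{lemma}\label{ideal}
\begin{enumerate}
\item The ideal $\n=\bigcap_r\m_r$ is non-zero and is the maximal ideal of a
valuation ring $\O'$ containing $\O$ and $\Qq$.
\item Every small subset of $\n$ lies in $\varepsilon\n$ for some non-zero
$\varepsilon\in\n$.
\item Let $x,h\in K$, and let $S\subseteq h\n$ and $C\subseteq K$ be small. There
is $x'\in x+h\O$ such that $S\subseteq(x'-c)\n$ for all $c\in C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In equicharacteristic zero with dense value group, $\n=\m$. Otherwise
$\n=\bigcap_r\pi^r\O$, where $\pi$ is the residue characteristic if that is
positive, and a uniformizer if not. So $\n$ is prime and contains no non-zero
integer. By density or saturation, $\n=\n^2\neq0$. This gives (1), and (2) follows
by saturation.

For (3), we may assume that $h\neq0$ and, by saturation, that $C$ is finite. The
points $x+jh$, for $j\in\mathbb{N}$, are pairwise incongruent modulo $h\n$. So one
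of them satisfies $x'-c\notin h\n$, and hence $h\n\subseteq(x'-c)\n$, for all
$c\in C$.
\end{proof}

\subsection{Hensel minimal fields}

Let $\R_0$ be the union of the sorts $K/(1+m\m)$, for integers $m\geq1$. These are
the leading terms used in \cite{CHRV}. We have $\R_0\subseteq\dcl(\R)$. Conversely
$\R\subseteq\dcl(\R_0)$, unless $K$ has residue characteristic zero and discrete
value group.

For $C\subseteq K$, let $\cl{C}=K\cap\acl(C)$. A \emph{closed field} is a small
set $F\subseteq K$ with $F=\cl{F}$. For a finite non-empty $P\subseteq K$ and
$m\geq1$, let $B_{P,m}(x)=\bigcap_{c\in P}(x+(x-c)m\m)$. We only use Hensel
minimality through the following statement.

\begin{fact}\label{hmin}
Let $C\subseteq K$.
\begin{enumerate}
\item For every $C\R_0$-definable $X\subseteq K$, there are a finite
$C$-definable set $P$ and $m\geq1$ such that $B_{P,m}(x)\subseteq X$ for all
$x\in X$. In particular, $K\cap\acl(C\R_0)=\cl{C}$.
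\item $\cl{C}\subseteq\dcl(C\R_0)$.
\item For every $C$-definable $g:K\to K$, there are a finite $C$-definable set
$P$ and $m\geq1$ such that $m^2q\in q'\O$ whenever $q$ and $q'$ are difference
quotients of $g$ on the same ball $B_{P,m}(x)$.
\item The operator $\cl{\cdot}$ is a pregeometry. If $a\in K^n$ is independent
over $C$, then every $C\R_0$-definable set containing $a$ is a neighborhood of
$a$, and every $C\R_0$-definable function $K^n\to K$ is differentiable at $a$.
\end{enumerate}
\end{fact}

Items (1) and (3) are \cite[Definitions~2.2.1, 2.2.7 and Theorem~2.2.8]{CHRV}, and
(2) is \cite[Lemma~2.3.1(4)]{CHRV}. Item (4) is dimension theory together with
almost everywhere differentiability; see \cite[Sections~5.1 and~5.3]{CHR} and
\cite[Section~3.1]{CHRV}.

\begin{definition}
The \emph{radius} of $x\in K$ over a closed field $F$ is the $\O'$-module
\[I(x/F)=\bigcap_{c\in F}(x-c)\n.\]
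\end{definition}

By saturation, it is zero only if $x\in F$. By Lemma~\ref{ideal}(2), we have
$\n I(x/F)=I(x/F)$. By Fact~\ref{hmin}(1),
\begin{equation}\label{weak}
x'\in x+I(x/F)\quad\text{implies}\quad x'\equiv_{F\R_0}x.
\end{equation}

\begin{lemma}\label{cauchy}
Let $F$ be a closed field, $g:\O\to\O$ an $F$-definable function, $s\in\O$, and
$w$ a non-zero element of $I(s/F)$. Then $g$ is differentiable at $s$ and
$wg'(s)\in\O$.
\end{lemma}

\begin{proof}
Since $s\notin F$, the derivative exists. Extend $g$ by zero, take $P$ and $m$ as
in Fact~\ref{hmin}(3), and let $h=w/m^2$. Then $h\in I(s/F)\subseteq\O$, so $s+h$
lies in $\O\cap B_{P,m}(s)$. Hence $wg'(s)=m^2hg'(s)$ lies in
$(g(s+h)-g(s))\O\subseteq\O$.
\end{proof}

\section{Contracting derivations}\label{derivations}

\subsection{Extending derivations}

\begin{definition}
A \emph{derivation} on a closed field $F$ is a map $\partial:F\to K$ such that
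$\partial(f(a))=df(a)\,\partial a$ for every finite tuple $a$ in $F$ and every
$\R_0$-definable function $f$ that is differentiable at $a$. It is
\emph{contracting} if $\partial c\in c\n$ for all $c\in F$. The contracting
derivations form an $\O'$-module $\Der(F)$.
\end{definition}

Fix a basis of $F$ for $\cl{\cdot}$. By Fact~\ref{hmin}, every element of $F$ can
be written $f(a)$, with $a$ a tuple from the basis and $f$ an $\R_0$-definable
function differentiable at $a$. Two such functions agree near $a$. By the chain
rule, every map from the basis to $K$ thus extends to a unique derivation. The
difficulty is to see when it is contracting.

\begin{lemma}\label{lift}
Let $F$ be a closed field, let $a\in K^n$ be independent over $F$ and let
$w\in I(a_1/F)$. Some $\partial\in\Der(\cl{Fa})$ vanishes on $F$ and satisfies
$\partial a_1=w$.
\end{lemma}

\begin{proof}
We may assume that $w\neq0$. Write $w=\varepsilon\varepsilon'\rho$, with
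$\varepsilon,\varepsilon'\in\n$ and $\rho\in I(a_1/F)$.

We first claim that for every $F\R_0$-definable $Z\subseteq K^n$ containing $a$,
there is a definable curve $\gamma:\O\to Z$ with $\gamma_1(s)=a_1+\rho s$. For
$n=1$ this is \eqref{weak}. For $n>1$, Fact~\ref{hmin} gives $m\geq1$ and an
$F\R_0$-definable function $h$ such that, with $z=a_n-h(a_{<n})$, the fiber
$Z_{a_{<n}}$ contains $h(a_{<n})+z(1+m\m)$. The set
\[Z'=\{b\in K^{n-1}:h(b)+z(1+m\m)\subseteq Z_b\}\]
is $F\R_0$-definable and contains $a_{<n}$. A curve in $Z'$ lifts to $Z$ through
$b\mapsto(b,h(b)+z)$, so the claim follows by induction.

The derivations on $\cl{Fa}$ that vanish on $F$ are the maps $f(a)\mapsto df(a)u$,
where $u\in K^n$ and $f$ ranges over the $F\R_0$-definable functions. Take
finitely many such functions $f_j$, with $f_j(a)\neq0$. By saturation, it suffices
to find $u$ with $u_1=w$ and $df_j(a)u\in f_j(a)\n$ for all $j$. At a point $b$
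where all the $f_j$ are differentiable, consider the module
\[J(b)=\{u_1:u\in K^n\text{ and }df_j(b)u\in f_j(b)\O\text{ for all }j\}.\]
After multiplication by $\varepsilon$, it is enough to show that
$\varepsilon'\rho\in J(a)$.

Suppose not. Let $Z$ be the set of points $b$ at which the $f_j$ are
differentiable, $v(f_j(b))=v(f_j(a))$ for all $j$, and $\varepsilon'\rho\notin
J(b)$. The last condition only involves $v(\varepsilon'\rho)$, so $Z$ is
$F\R_0$-definable. It contains $a$. Let $\gamma:\O\to Z$ be given by the claim, and
let $g_j=(f_j\circ\gamma)/f_j(a)$, a function $\O\to\O$. Let $F'$ be a closed field
over which $\gamma$ and the $g_j$ are defined. By Lemma~\ref{ideal}(3), there is
$s\in\O$ with $\varepsilon'\in I(s/F')$. Then $\gamma$ is differentiable at $s$.
The vector $u=\varepsilon'\gamma'(s)$ has first coordinate $\varepsilon'\rho$, and
Lemma~\ref{cauchy} gives
\[df_j(\gamma(s))u=\varepsilon'g_j'(s)f_j(a)\in f_j(\gamma(s))\O.\]
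So $\varepsilon'\rho\in J(\gamma(s))$, although $\gamma(s)\in Z$.
\end{proof}

Let $\delta:F\to K$ be an additive map with $\delta c\in c\n$ for all $c$. We say
that $w\in K$ is \emph{admissible} for $x\in K$ if
\[w-\delta c\in(x-c)\n\quad\text{for all }c\in F.\]
Admissible values always exist. Indeed, $\delta c-\delta c'\in(c-c')\n$, so the
sets $\delta c+(x-c)\n$ meet pairwise. They therefore form a chain, whose
intersection is non-empty by saturation. If $x\in F$, the only admissible value is
$\delta x$.

\begin{proposition}\label{extend}
Let $\partial\in\Der(F)$ and let $w$ be admissible for $x$. Then $\partial$ extends
to a contracting derivation on $\cl{Fx}$ with $\partial x=w$.
\end{proposition}

\begin{proof}
We may assume that $x\notin F$. Let $\partial'$ be the derivation on $\cl{Fx}$ that
extends $\partial$ and sends $x$ to $w$. It suffices to show that $\partial'$ is
contracting on $\cl{a}$, for every independent tuple $a\in K^n$ with $a_{<n}$ in
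$F$ and $a_n=x$. We know that
\[\partial'(a_i-c)\in(a_i-c)\n\quad\text{for all $i$ and all }c\in\cl{a_{<i}}.\]
This property persists if we subtract a contracting derivation. If a derivation
with this property vanishes on $a_{<i}$, its value at $a_i$ lies in
$I(a_i/\cl{a_{<i}})$. By Lemma~\ref{lift}, it then agrees on $a_{\leq i}$ with an
element of $\Der(\cl{a})$, which we subtract. After $n$ subtractions we reach zero.
So $\partial'$ is a sum of contracting derivations on $\cl{a}$.
\end{proof}

In particular, a contracting derivation has a contracting extension to every
larger closed field.

\begin{lemma}\label{ball}
Let $\partial\in\Der(F)$, $x\in F$ and $h,w\in K$, with $w-\partial x\in h\n$. There
are $x'\in x+h\O$ and a contracting extension of $\partial$ with $\partial x'=w$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{ideal}(3) to $C=F$ and $S=h\n\cap\{w-\partial c:c\in F\}$. For
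$c\in F$, we have
\[w-\partial c=(w-\partial x)+\partial(x-c)\in h\n+(x'-c)\n.\]
So $w-\partial c$ lies in one of these two modules. In both cases it lies in
$(x'-c)\n$. Hence $w$ is admissible for $x'$.
\end{proof}

\subsection{Types over the leading terms}

\begin{proposition}\label{types}
Let $F$ be a closed field. Then $x'\equiv_{F\R}x$ if and only if
$x'-x\in I(x/F)$.
\end{proposition}

\begin{proof}
The second condition says that $\rv_r(x'-c)=\rv_r(x-c)$ for all $r$ and all
$c\in F$, so it is necessary. It is sufficient by \eqref{weak}, except when the
residue characteristic is zero and there is a uniformizer $\pi$.

In that case, take a contracting derivation $\partial$ that vanishes on $F$ and
sends $x$ to $x'-x$. For $y\in K$, any contracting extension satisfies
$\partial y\in y\n=y\pi^r\n$. By Lemma~\ref{ball}, we can extend $\partial$ so that
it vanishes on a representative of $\rv_r(y)$. Repeating this, given a finite
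tuple $\xi$ in $\R$, we can make $\partial$ vanish on a closed field
$F'\supseteq F$ with $\xi\in\dcl(F')$. Then $x'-x=\partial(x-c)\in(x-c)\n$ for all
$c\in F'$. By \eqref{weak}, $x'\equiv_{F\xi}x$.
\end{proof}

It follows that $K\cap\acl(F\R)=F$. From now on, we treat derivations and
automorphisms together.

\begin{definition}
A \emph{motion} on a closed field $F$ is either a contracting derivation, or a map
$\sigma-\id$ where $\sigma:F\to K$ is elementary over $\R$. An extension of a
motion always means a motion of the same kind.
\end{definition}

A motion $\delta$ is additive and satisfies $\delta c\in c\n$. A motion on
$\cl{C}$ is determined by its restriction to $C$, and it takes its values in
$\cl{C\cup\delta C}$.

\begin{proposition}\label{motion}
A motion $\delta$ on $F$ has an extension to $\cl{Fx}$ with $\delta x=w$ if and
only if $w$ is admissible for $x$.
\end{proposition}

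\begin{proof}
Necessity is clear, and derivations were treated in Proposition~\ref{extend}. If
$\delta=\sigma-\id$, admissibility means that $\rv_r(x+w-\sigma c)=\rv_r(x-c)$ for
all $r$ and $c$. By Proposition~\ref{types} and compactness, each formula in
$\tp(x/F\R)$ follows from finitely many conditions $\rv_r(y-c)=\rv_r(x-c)$ on the
variable $y$. So $\sigma\cup\{x\mapsto x+w\}$ is elementary over $\R$. It extends
to $\cl{Fx}\subseteq\dcl(Fx\R)$.
\end{proof}

We obtain the usual consequences of stable embeddedness, which will be used
without further mention.

\begin{corollary}
Let $a$ be a small tuple in $\eq{K}$. Its orbit under $\Aut(K/A\R)$ is the set of
realizations of $\tp(a/A\R)$, and this type is equivalent to a small set of
formulas. If $a$ is fixed by $\Aut(K/A\R)$, then $a\in\dcl(A\R)$.
\end{corollary}

\begin{proof}
By Proposition~\ref{motion} and back-and-forth, any map $F\to K$ that is
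elementary over $\R$ extends to an element of $\Aut(K/\R)$. The same proof shows
that the type over $\R$ of a small tuple $b$ in $K$ is equivalent to a small set
of formulas $p(y)$. Choose $b$ so that $A=f(b)$ and $a=g(b)$, for tuples $f$ and
$g$ of $\emptyset$-definable maps. The orbit of $a$ is then defined by
$\exists y\,(p(y)\wedge f(y)=A\wedge g(y)=x)$. All the assertions follow by
compactness.
\end{proof}

\section{Generic extensions}\label{generic}

\subsection{Generic tuples}

\begin{definition}
A closed field $F$ \emph{supports} $A$ if $A\subseteq\dcl(F\R)$. The \emph{radius}
$I(x/A)$ is the union of the modules $I(x/F)$, where $F$ ranges over the supports
of $A$.
\end{definition}

The supports of a set $C\subseteq K$ are the closed fields that contain it, so
$I(x/C)=I(x/\cl{C})$. In general, $I(x/A)$ is an $\O'$-module and
$\n I(x/A)=I(x/A)$. By Proposition~\ref{types}, all elements of $x+I(x/A)$ have the
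same type over $A\R$.

\begin{definition}
Let $D$ be a closed field. A small well-ordered tuple $b=(b_i)_{i<\lambda}$ in $K$
is \emph{$A$-generic over $D$} if, for all $i$,
\[I(b_i/Ab_{<i})\cap\cl{Db_{<i}}\subseteq I(b_i/\cl{Db_{<i}}).\]
\end{definition}

\begin{lemma}\label{exist}
Every small well-ordered tuple in $K$ has a conjugate over $A$ that is
$A$-generic over $D$.
\end{lemma}

\begin{proof}
By transfinite induction, it suffices to treat one element $x$. Let
$S=I(x/A)\cap D$. Consider the partial type in $x'$ saying that
$x'\equiv_{A\,v(D)}x$ and $S\subseteq I(x'/D)$. Every finite $S_0\subseteq S$ lies in
$h\n$ for some $h\in I(x/A)$. Lemma~\ref{ideal}(3) gives $x'\in x+h\O$ with
$S_0\subseteq I(x'/D)$, and then $x'\equiv_{A\R}x$. So the partial type has a
realization $x'$.

An automorphism over $A\,v(D)$ that sends $x$ to $x'$ maps $I(x/A)$ to $I(x'/A)$.
Membership in a submodule of $K$ only depends on the valuation, so
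$I(x'/A)\cap D=S\subseteq I(x'/D)$.
\end{proof}

The next lemma is the heart of the paper.

\begin{lemma}\label{amalgam}
Let $F\subseteq F'\subseteq D$ be closed fields such that $F$ supports $A$, and let
$b$ be $A$-generic over $D$. Let $\delta$ be a motion on $F'$ with values in $D$.
If $\delta|_F$ has an extension that vanishes on $b$, then so does $\delta$.
\end{lemma}

\begin{proof}
Let $\delta_0$ be the given extension of $\delta|_F$. Assume inductively that
$\delta$ has been extended to $\cl{F'b_{<i}}$ and vanishes on $b_{<i}$. It then
agrees with $\delta_0$ on $\cl{Fb_{<i}}$, and its values lie in $\cl{Db_{<i}}$. By
Proposition~\ref{motion}, we have to show that $0$ is admissible for $b_i$.

Suppose that $\delta c\notin(b_i-c)\n$ for some $c\in\cl{F'b_{<i}}$. For every
$c_0\in\cl{Fb_{<i}}$, we have
\[\delta c=\delta_0(c_0-b_i)+\delta(c-c_0)\in(b_i-c_0)\n+(c-c_0)\n
\subseteq(b_i-c_0)\n+(b_i-c)\n.\]
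The last two modules are nested, so $\delta c\in(b_i-c_0)\n$. Therefore
\[\delta c\in I(b_i/\cl{Fb_{<i}})\subseteq I(b_i/Ab_{<i}).\]
Since $\delta c\in\cl{Db_{<i}}$, genericity gives
$\delta c\in I(b_i/\cl{Db_{<i}})\subseteq(b_i-c)\n$, a contradiction.
\end{proof}

\subsection{Killing imaginaries}

\begin{definition}
Let $F$ support $A$. A motion on $F$ \emph{kills} $A$ if it has an extension that
vanishes on some support of $A$. We write $\Der_A(F)$ for the set of contracting
derivations on $F$ that kill $A$.
\end{definition}

A motion kills a subset of $F$ exactly when it vanishes on it.

\begin{proposition}\label{kill}
Let $F$ support $A$ and $B$, and let $\delta$ be a motion on $F$.
\begin{enumerate}
\item Assume that $\delta$ kills $A$. For every large enough closed field $D$ and
every tuple $b$ that is $A$-generic over $D$, some extension of $\delta$ vanishes
on $b$.
\item An extension of $\delta$ kills $A$ if and only if $\delta$ does.
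\item The motion $\delta$ kills $A\cup B$ if and only if it kills $A$ and $B$.
\item $\Der_A(F)$ is an $\O'$-module, and $\n\Der_A(F)=\Der_A(F)$.
\item For $x\in F$, we have $I(x/A)=\{\partial x:\partial\in\Der_A(F)\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\delta'$ be an extension to some $F'$ that vanishes on a support
$E\subseteq F'$ of $A$. Let $D$ contain $F'\cup\delta'F'$. The zero motion on $E$
extends by zero to $\cl{Eb}$, so Lemma~\ref{amalgam} applies to $E\subseteq F'$.

(2) One direction is trivial. Assume that $\delta$ kills $A$ and let $\delta'$ be
any extension, defined on $F'$. Choose $D$ as in (1), containing
$F'\cup\delta'F'$. A conjugate over $A$ of a support of $A$ is again a support. So
by Lemma~\ref{exist}, some support has an enumeration $b$ that is $A$-generic over
$D$. By (1), some extension of $\delta$ vanishes on $b$. By Lemma~\ref{amalgam},
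so does some extension of $\delta'$.

(3) If $\delta$ kills $A$ and $B$, extend it so that it vanishes on a support $E$
of $A$. By (2), it can be extended again so that it vanishes on a support $E'$ of
$B$. It then vanishes on $\cl{EE'}$. The converse is trivial.

(4) By (1) and Lemma~\ref{exist}, two elements of $\Der_A(F)$ have extensions that
vanish on the same support $E$. So $\Der_A(F)$ is an $\O'$-module. By
Lemma~\ref{ideal}(2), a contracting derivation on $\cl{FE}$ remains contracting
after division by a suitable non-zero $\varepsilon\in\n$.

(5) The set $I(x/E)$ consists of the values that are admissible for $x$ with
respect to the zero derivation on $E$. Now apply Proposition~\ref{motion}.
\end{proof}

Let $e$ be the class of $a\in K^n$ for a $\emptyset$-definable equivalence
relation. Every conjugate of $a$ over $e$ represents $e$. So, by (1) and
Lemma~\ref{exist}, a motion kills $e$ if and only if it has an extension that
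vanishes on a representative of $e$. This is the definition given in the
introduction.

\section{The Jacobian criterion}\label{criterion}

\subsection{Internal closure}

Let $\Int(A)$ be the union of all $A$-definable $\R$-internal sets.

\begin{theorem}\label{jacobian}
Let $e\in\eq{K}$ and let $F$ support $Ae$. The following are equivalent:
\begin{enumerate}
\item $e\in\Int(A)$;
\item $\Der_A(F)\subseteq\Der_e(F)$;
\item $I(x/Ee)=I(x/E)$ for every support $E$ of $A$ and every $x\in K$;
\item every support of $A$ supports $e$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a small model $N\prec K$ with $A\subseteq\dcl(N)$.

(1)$\Rightarrow$(2). Let $X$ be an $A$-definable $\R$-internal set containing $e$.
A surjection onto $X$ from a subset of some $\RV_r^k$ can be defined over $N$. So
$N$ supports $e$, and so does every conjugate of $N$ over $A$, for the same reason.
By Proposition~\ref{kill}(1) and Lemma~\ref{exist}, each element of $\Der_A(F)$ has
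an extension that vanishes on such a conjugate.

(2)$\Rightarrow$(3). By Proposition~\ref{kill}(2), the inclusion in (2) persists
when $F$ grows. So we may assume that $F$ contains $E$ and $x$. Then
$\Der_E(F)\subseteq\Der_A(F)\subseteq\Der_e(F)$. Hence $\Der_{Ee}(F)=\Der_E(F)$ by
Proposition~\ref{kill}(3), and we conclude by Proposition~\ref{kill}(5).

(3)$\Rightarrow$(4). Let $E$ support $A$. We show by induction on $n$ that
$a\equiv_{E\R}a'$ implies $a\equiv_{Ee\R}a'$, for $a,a'\in K^n$. By the induction
hypothesis, after moving $a'$ by $\Aut(K/Ee\R)$ we may assume that
$a'_{<n}=a_{<n}$. Let $E'=\cl{Ea_{<n}}$. By Proposition~\ref{types},
$a'_n-a_n\in I(a_n/E')=I(a_n/E'e)$. So $a'_n\equiv_{E'e\R}a_n$, as required. Now take
$a$ such that $e\in\dcl(a)$. We see that $\Aut(K/E\R)$ fixes $e$, so
$e\in\dcl(E\R)$.

(4)$\Rightarrow$(1). For $\tau\in\Aut(K/A)$, the field $\tau^{-1}N$ supports $A$,
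so $\tau e\in\dcl(N\R)$. Thus the realizations of $\tp(e/A)$ are covered by the
$N$-definable $\R$-internal sets. By compactness, finitely many of these cover an
$A$-definable set containing $e$.
\end{proof}

\begin{corollary}\label{transitive}
\begin{enumerate}
\item If $C\subseteq K$ is small, then $\Int(C)=\dcl(C\R)$.
\item If $B\subseteq\Int(A)$, then $A$ and $AB$ have the same supports, and
$\Int(AB)=\Int(A)$.
\item Let $f:X\to Y$ be a definable map between interpretable sets. If $Y$ and all
fibers of $f$ are $\R$-internal, then so is $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first two statements follow from condition (4) of the theorem. For the third,
let $A$ define $f$, $X$ and $Y$. Each $e\in X$ lies in $\Int(Af(e))=\Int(A)$, and
we conclude by compactness.
\end{proof}

\subsection{Tangent distributions}

For $a\in K^n$, we define the module
\[T_a(A)=\{\partial a:\partial\in\Der_A(F)\}\subseteq K^n,\]
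where $F$ supports $Aa$. By Proposition~\ref{kill}(2), it does not depend on $F$.
Let $T_a=T_a(\emptyset)$. A derivation on $\cl{a}$ is determined by its value at
$a$. So if $e\in\dcl(a)$, a contracting derivation kills $e$ exactly when
$\partial a\in T_a(e)$, and Theorem~\ref{jacobian} becomes
\begin{equation}\label{tangent}
e\in\Int(A)\quad\text{if and only if}\quad T_a(A)\subseteq T_a(e).
\end{equation}

\begin{corollary}\label{helly}
Let $a\in K^n$ and let $A\subseteq\dcl(a)$ be finite. There is $B\subseteq A$ with
$|B|\leq n$ and $A\subseteq\Int(B)$.
\end{corollary}

\begin{proof}
By Proposition~\ref{kill}(3), $T_a(B)=T_a\cap\bigcap_{e\in B}T_a(e)$ for all
$B\subseteq A$. Choose $B$ minimal with $T_a(B)=T_a(A)$. By \eqref{tangent},
$A\subseteq\Int(B)$. For each $e\in B$, pick $u_e\in T_a(B\setminus\{e\})\setminus
T_a(e)$. No $u_e$ is an $\O$-linear combination of the others, so $|B|\leq n$.
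\end{proof}

Let $\E$ be a $\emptyset$-definable equivalence relation on $X\subseteq K^n$. We
write $T_a\E=T_a(e)$, where $e$ is the class of $a$. A vector $u$ lies in $T_a$ if
and only if
\begin{equation}\label{Ta}
df(a)u\in f(a)\n\quad\text{for every $\R_0$-definable $f$ differentiable at $a$.}
\end{equation}
Indeed, this condition makes $f(a)\mapsto df(a)u$ a well-defined contracting
derivation on $\cl{a}$. Quantifying over the parameters from $\R_0$, we see that
the relation $u\in T_a$ is type-definable over $\emptyset$. So is the relation
$u\in T_a\E$, since it says that $(u,0)\in T_{(a,b)}$ for some $b$ with $a\E b$.

\begin{theorem}\label{distribution}
There is a distribution $\D$ on $X$ such that $T_a\E=T_a\cap\n\D_a$ for all
$a\in X$.
\end{theorem}

We call any such $\D$ a \emph{tangent distribution} of $\E$.

\begin{proof}
Let $a\in X$, let $Y$ be its class and let $e=\code{Y}$. For $b\in\pi_{\leq i}(Y)$,
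let $J(e,b)$ be the largest module $J$ such that
$\{b_{<i}\}\times(b_i+J)\subseteq\pi_{\leq i}(Y)$. Call $u\in K^n$
\emph{obstructed} at $a$ if there are $i\leq n$, $b\in\pi_{\leq i}(Y)$ and a
contracting derivation $\partial$ such that
\[\partial a=u,\qquad\partial b_{<i}=0,\qquad\partial b_i\notin J(e,b).\]
By \eqref{Ta}, this condition on $(a,u)$ is type-definable over $\emptyset$. No
$u\in T_a\E$ is obstructed. Indeed, $\partial$ would kill $e$ and $b_{<i}$, and
Proposition~\ref{kill} would give $\partial b_i\in I(b_i/eb_{<i})\subseteq J(e,b)$.

The sets $T_a\E$ are modules and are type-definable uniformly in $a$. By
compactness, there is a $\emptyset$-definable family of sets $S_a\supseteq T_a\E$
such that no $\O$-linear combination of $n$ elements of $S_a$ is obstructed at
$a$. Let $\D_a$ be the span of $S_a$. By \eqref{cara}, $\D$ is a distribution and
$\D_a$ contains no obstructed vector. We have
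$T_a\E=\n T_a\E\subseteq T_a\cap\n\D_a$.

Conversely, let $u\in T_a\cap\n\D_a$. As $T_a=\n T_a$ and $\n=\n^2$, we can write
$u=\varepsilon_1\cdots\varepsilon_nu'$ with $\varepsilon_i\in\n$ and
$u'\in T_a\cap\D_a$. By induction on $i$, we find $b_{\leq i}\in\pi_{\leq i}(Y)$ and
a contracting derivation that vanishes on $b_{\leq i}$ and sends $a$ to
$\varepsilon_1\cdots\varepsilon_iu'$. Let $b_{<i}$ and $\partial$ come from the
previous step. Choose $y$ with $(b_{<i},y)\in\pi_{\leq i}(Y)$, extend $\partial$ to
$y$, and let $h=\partial y$. Since $\partial a\in\D_a$ is not obstructed,
$\{b_{<i}\}\times(y+h\O)\subseteq\pi_{\leq i}(Y)$. By Lemma~\ref{ball}, some
extension of $\varepsilon_i\partial$ vanishes at a point $b_i\in y+h\O$. This
completes the induction. For $i=n$, we obtain $u\in T_a\E$.
\end{proof}

\begin{theorem}\label{compare}
Let $\E$ and $\E'$ be $\emptyset$-definable equivalence relations on $X$, with
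tangent distributions $\D$ and $\D'$. The following are equivalent:
\begin{enumerate}
\item $\E\preceq\E'$;
\item $T_a\E\subseteq T_a\E'$ for all $a\in X$;
\item $\D\preceq\D'$.
\end{enumerate}
\end{theorem}

\begin{proof}
By compactness, (1) holds if and only if $a/\E'\in\Int(a/\E)$ for all $a\in X$. By
\eqref{tangent}, this is (2).

Assume (2). By saturation, $\n\D_a=\bigcap_r\m_r\D_a$. So the conditions
$u\in\m_r\D_a$, for all $r$, together with \eqref{Ta}, imply $u\in\D'_a$. By
compactness, finitely many of these conditions suffice, uniformly in $a$. Merge
the families of functions that they involve into one family $f$. For large $r$,
every element of $\m_r(\D_a\cap\Lambda^f_a)$ satisfies them. This proves (3).

Assume (3), with witnesses $r$ and $f$. Since $T_a\E\subseteq\D_a\cap\Lambda^f_a$,
we have
\[T_a\E=\n^2T_a\E\subseteq\n\,\m_r(\D_a\cap\Lambda^f_a)\subseteq\n\D'_a.\]
Hence $T_a\E\subseteq T_a\cap\n\D'_a=T_a\E'$.
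\end{proof}

\begin{example}
Let $\E$ be the orbit relation of the flow $\Phi$ of a vector field $\theta$, as in
Section~\ref{intro flow}. Then $\D_a=\O\theta(a)$ is a tangent distribution. To see
this, let $b=\Phi(a,s)$ with $s\in\m$. The flow preserves $\theta$, so
\[\partial b=d_x\Phi(a,s)\,(\partial a+\partial s\cdot\theta(a)),\]
and $d_x\Phi(a,s)$ is invertible. If $\partial b=0$, then $\partial
a\in\n\theta(a)$. Conversely, if $\partial a=\varepsilon\theta(a)$ with
$\varepsilon\in\n$, then Lemma~\ref{ball} provides $s\in\m$ and an extension with
$\partial s=-\varepsilon$, so that $\partial b=0$. In particular, the imaginary of
\cite{HHM13} is classified by the equation $dy=y\,dx$, with $dx$ ranging over $\O$.
\end{example}

\subsection{Types over the internal closure}

We now explain how to go back from tangent vectors to sets. For $a,a'\in K^n$,
write $a\sim_Aa'$ if $a\equiv_{E\R}a'$ for some support $E$ of $A$. This is an
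analogue of having the same Lascar strong type. If $e\in\dcl(a)$, then by
\eqref{tangent} and Corollary~\ref{transitive}(1), the supports of $e$ are the
closed fields $E$ with $T_a(E)\subseteq T_a(e)$. So the set of $a'$ with
$a'\sim_ea$ can be read off from the module $T_a(e)$.

\begin{proposition}\label{strong}
\begin{enumerate}
\item Let $E$ support $A$. Any finite number of instances of $\sim_A$ are witnessed
by a single conjugate of $E$ over $A$. In particular, $\sim_A$ is an equivalence
relation that is type-definable over $A$.
\item For each $a\in K^n$, there is a small set $B$ with
$A\subseteq B\subseteq\Int(A)$ such that the $\sim_A$-class of $a$ is its orbit
under $\Aut(K/B\R)$. Hence this class is the set of realizations of
$\tp(a/\Int(A))$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose that $a'=\sigma a$, where $\sigma\in\Aut(K/E'\R)$ and $E'$ supports
$A$. The motion $\sigma-\id$ on $\cl{E'a}$ kills $A$. By
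Proposition~\ref{kill}(1), $a\equiv_{b\R}a'$ for every $b$ that is $A$-generic over
a large enough field. We conclude by Lemma~\ref{exist}.

(2) We argue by induction on $n$. Assume the statement for $a$ and consider a tuple
$(a,x)$. By Corollary~\ref{transitive}(2), we may enlarge $A$ so that the orbit of
$a$ under $\Aut(K/A\R)$ is a $\sim_A$-class. Let $Q$ be the orbit of $(a,x)$ and
let $I=I(x/Aa)$. For $(b,y)\in Q$, Proposition~\ref{types} shows that
$(b,y)\sim_A(b,y')$ if and only if $y'-y\in I$. So $I$ is type-definable. It is
therefore the intersection of a small family of definable modules $J$, and these
are $\R$-definable.

Let $(b,y)$ and $(b',y')$ be in $Q$. There are a support $E$ of $A$ and
$\sigma\in\Aut(K/E\R)$ with $\sigma b=b'$, and $\sigma y$ is independent of these
choices modulo $I$. Write $(b,y)\approx_J(b',y')$ if $\sigma y-y'\in J$. This is
an equivalence relation on $Q$, because $\sigma$ preserves $J$ and, by (1), one
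support can be used for any three points. Both $\approx_J$ and its complement in
$Q^2$ are type-definable over a small subset of $A\R$. By compactness, $\approx_J$
is induced by an $A\R$-definable equivalence relation on a definable superset of
$Q$. Let $f_J$ be the class of $(a,x)$ for this relation.

For every support $E$ of $A$, the group $\Aut(K/E\R)$ fixes $f_J$. So
$f_J\in\Int(A)$ by Theorem~\ref{jacobian}. Let $B$ consist of $A$ and the $f_J$.
The intersection of the relations $\approx_J$ is the restriction of $\sim_A$ to
$Q$, so $B$ is as required. The last assertion holds because
$B\R\subseteq\Int(A)\subseteq\dcl(E\R)$ for every support $E$ of $A$.
\end{proof}

\section{Eliminating imaginaries}\label{eliminating}

\subsection{Foliations}

The cells of \cite{CHR} have centers, which need not exist over imaginary
parameters. We construct a decomposition that does without them.

\begin{lemma}\label{orbit}
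If $x\in K$ and $\sigma\in\Aut(K/A\R)$, then $(\sigma x-x)\n\subseteq I(x/A)$.
\end{lemma}

\begin{proof}
We may assume that $h=\sigma x-x$ is non-zero. Since $\sigma^jh\in h+h\n$, we have
$\sigma^jx\in x+jh+h\n$. So the points $\sigma^jx$ are pairwise incongruent modulo
$h\n$. Let $w\in h\n$ and let $E$ support $A$. The orbit of $x$ under
$\Aut(K/A\R)$ is type-definable. As in Lemma~\ref{ideal}(3), it therefore contains
a point $x'$ with $w\in I(x'/E)$. Finally, $I(x'/E)\subseteq I(x'/A)=I(x/A)$.
\end{proof}

An almost module is preserved by $\Aut(K/\R)$, so it is $\R$-definable.

\begin{proposition}\label{cells}
Let $(X_e)_{e\in S}$ be a $\emptyset$-definable family of subsets of $K^n$, indexed
by an interpretable set $S$. There is a $\emptyset$-definable family of maps
$\chi_e:X_e\to\eq{\R}$ whose non-empty fibers are boxes.
\end{proposition}

\begin{proof}
Assume first that $n=1$. For $x\in X_e$, let $J_0(x)$ be the largest module with
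$x+J_0(x)\subseteq X_e$. It contains $I(x/e)$. The conditions $x\in X_e$,
$x'\equiv_{e\R}x$ and $\varepsilon\in\n$ are type-definable over $\emptyset$. By
Lemma~\ref{orbit}, they imply $\varepsilon(x'-x)\in J_0(x)$. By compactness, there
is an $r$, independent of $e$ and $x$, such that
\begin{equation}\label{unif}
\m_r(x'-x)\subseteq J_0(x)\quad\text{whenever }x'\equiv_{e\R}x.
\end{equation}
Fix $e$ and $x$, write $J_0=J_0(x)$, and set
\[J=\{h:\m_rh\subseteq J_0\},\qquad W=\{y\in x+J:y+J_0\subseteq X_e\},\qquad
H=\{h:h+W=W\}.\]
Then $J_0\subseteq H\subseteq J$, so $H$ is an almost module, and
$x+H\subseteq W\subseteq X_e$.

The coset $x+H$ is $e\R$-definable. Indeed, let $\sigma\in\Aut(K/e\R)$. By
\eqref{unif}, $\sigma x\in x+J$, so $\sigma W=W$. For $y\in W$, we have
\[(\sigma y-y)-(\sigma x-x)\in(y-x)\n\subseteq J_0.\]
Since $W$ is a union of cosets of $J_0$, it follows that $W+(\sigma x-x)=W$. So
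$\sigma x\in x+H$, and $\sigma$ preserves $x+H$.

As $x$ varies, these cosets partition $X_e$. To check this, it suffices to show
that $J_0(y)=J_0$ for $y\in x+H$, because $y$ then gives the same $J$, $W$ and $H$.
If $J=J_0$, then $y\in x+J_0$ and this is clear. Otherwise, note that
$J_0(y)\supseteq J_0$. If the inclusion were strict, there would be
$h\in J\setminus J_0$ with $y+h\O\subseteq X_e$, and so $y+h\O\subseteq W$.
Translating by $x-y\in H$ would give $x+h\O\subseteq X_e$, against the definition
of $J_0$.

By compactness, all these cosets occur in one $\emptyset$-definable family
$(Y_{e,\xi})$, where $\xi$ is a finite tuple from $\R$. Let $\chi_e(x)$ be the pair
formed by $\code{H}$ and the code of $\{\xi:Y_{e,\xi}=x+H\}$. It is fixed by
$\Aut(K/\R)$, so it lies in $\eq{\R}$. This settles the case $n=1$, with a map
whose value determines $H$.

Now let $n>1$. Apply the first case to the fibers $X_{e,b}\subseteq K$, for
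$b\in K^{n-1}$, to get maps $\chi_{e,b}$. Let $\psi_e(b)\in\eq{\R}$ be the code of
the image of $\chi_{e,b}$. Apply the induction hypothesis to the sets
$\{b\in\pi_{<n}(X_e):\psi_e(b)=\eta\}$, indexed by $(e,\eta)$, to get maps
$\chi'_{e,\eta}$. Put
\[\chi_e(b,y)=\bigl(\psi_e(b),\ \chi'_{e,\psi_e(b)}(b),\ \chi_{e,b}(y)\bigr).\]
Fixing the first two components confines $b$ to a box on which the image of
$\chi_{e,b}$ is constant. Fixing the third then selects, above every point of this
box, one coset of a fixed almost module.
\end{proof}

\begin{theorem}\label{EI}
Let $\E$ be a $\emptyset$-definable equivalence relation on $X\subseteq K^n$. There
is a $\emptyset$-definable map $\chi:X\to\eq{\R}$ such that ``$a\E b$ and
$\chi(a)=\chi(b)$'' is a foliation. The class of $a$ is interdefinable over $\R$
with the code of the leaf through $a$. This foliation has the same tangent
distributions as $\E$.
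\end{theorem}

\begin{proof}
Apply Proposition~\ref{cells} to the family of classes, and let
$\chi(a)=\chi_e(a)$, where $e$ is the class of $a$. If $Y$ is the leaf through $a$,
then $e\in\dcl(\code{Y})$ and $\code{Y}\in\dcl(e,\chi(a))$. In particular $e$ and
$\code{Y}$ have the same supports, so $T_a(e)=T_a(\code{Y})$.
\end{proof}

Theorems~\ref{EI} and~\ref{compare} together form the classification announced in
the introduction.

\subsection{The algebraic case}

Say that $K$ is \emph{algebraically bounded} if, for every $C\subseteq K$, the
field $\cl{C}$ is algebraic over the field generated by $C$ and $\cl{\emptyset}$.
By \cite{Bas,Fle}, this holds for henselian fields of characteristic zero whose
only additional structure is on $\R_0$. The next theorem recovers the role that
modules play in \cite{RKV}, up to $\R$-internal sets, for every value group and
every residue characteristic.

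\begin{theorem}\label{algebraic}
Assume that $K$ is algebraically bounded. For every $e\in\eq{K}$, there is a
definable module $U$ such that $\Int(e)=\Int(\code{U})$.
\end{theorem}

\begin{proof}
Choose $a\in K^n$ with $e\in\dcl(a)$ and let $P$ be its $\sim_e$-class. By
Proposition~\ref{strong}, $P$ is the intersection of a small directed family of
definable sets $Y$ with codes in $\Int(e)$. Let $\mu_{i,d}(y)$ be the vector of all
monomials of degree at most $d$ in $y_1,\dots,y_i$. Let $A\subseteq\Int(e)$ be the
set of codes of the $\O$-spans of the sets $\mu_{i,d}(Y)$. We claim that
$e\in\Int(A)$. This only involves finitely many of these modules, and we can then
take $U$ to be their product.

We have $T_a(e)\subseteq T_a(A)$, and by \eqref{tangent} we must prove equality.
Filter both modules by the number of vanishing initial coordinates. By
Proposition~\ref{kill}, the successive quotients are $I(a_i/ea_{<i})$ and
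$I(a_i/Aa_{<i})$. So suppose, for a contradiction, that
\[w\in I(a_i/Aa_{<i})\setminus I(a_i/ea_{<i}).\]
Choose $h\in I(a_i/Aa_{<i})$ and $\varepsilon\in\n$ with $w\in\varepsilon h\n$.

Let $b\equiv_ea$. The field $\cl{ba_{<i}}$ supports $ea_{<i}$, so it contains some
$c$ with $w\notin(a_i-c)\n$. Then $c\in a_i+w\O'\subseteq a_i+\varepsilon h\O$. By
algebraic boundedness, there is a polynomial $Q_b(y_1,\dots,y_i)$ with
coefficients in $\cl{\emptyset}[b]$ such that
\[q_b(s)=Q_b(a_{<i},a_i+sh)\]
is non-zero and has a root in $\varepsilon\O$. By compactness, the degree of $Q_b$
can be bounded by some $d$ that does not depend on $b$. Write $\mu=\mu_{i,d}$.

For $s=0,\dots,d$, the point $p_s=(a_{<i},a_i+sh)$ has the same type as
$a_{\leq i}$ over $A$. So $\mu(p_s)$ lies in the span of $\mu(Y)$ for every $Y$. By
\eqref{cara} and saturation, there is a finite $P_0\subseteq P$ such that the span
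of $\mu(P_0)$ contains all the $\mu(p_s)$. By Proposition~\ref{strong}(1), there is
$b\equiv_ea$ such that $y\equiv_{b\R}a$ for all $y\in P_0$. For these $y$, we have
$v(Q_b(y_{\leq i}))=v(q_b(0))$. Since $Q_b$ is a linear function of $\mu$, we get
$q_b(s)\in q_b(0)\O$ for $s=0,\dots,d$. By interpolation, all coefficients of $q_b$
lie in $q_b(0)\O'$. Hence $q_b(0)\neq0$ and $q_b$ has no root in $\n$, a
contradiction.
\end{proof}

\subsection{Sets orthogonal to the value group}

We end with the analogue of the last result of \cite{RKV}. As there, an
interpretable set is \emph{orthogonal to $\Gamma$} if every definable map from it
to $\eq{\Gamma}$ has finite image.

\begin{corollary}\label{orthogonal}
Every interpretable set $X$ that is orthogonal to $\Gamma$ is $\R$-internal. If
$\Gamma$ is stably embedded, then $X$ is internal to $\O/\m_r$ for some $r$. If,
moreover, the residue characteristic is zero and $\Gamma$ is dense, then $X$ is
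internal to the residue field.
\end{corollary}

\begin{proof}
Let $A$ define $X$. If $X$ is not $\R$-internal, it has an element
$e\notin\Int(A)$. By Theorem~\ref{jacobian}, there are a support $E$ of $A$, an
element $x\in K$ and some $w\in I(x/E)\setminus I(x/Ee)$. Choose $h\in I(x/E)$ with
$w\in h\n$. By Lemma~\ref{orbit}, $\Aut(K/Ee\R)$ preserves $x+h\O$. So
$x+h\O=\beta(e)$ for an $E\R$-definable map $\beta:X\to K/h\O$. By
Proposition~\ref{types}, the image of $\beta$ contains $y+h\O$ for every
$y\in x+I(x/E)$. Now $I(x/E)$ contains $h/\varepsilon$ for some non-zero
$\varepsilon\in\n$, and the interval $[0,v(\varepsilon))$ is infinite. So the
distance from $x$ to $\beta(e')$ takes infinitely many values as $e'$ ranges over
$X$. This contradicts orthogonality.

Thus there is a definable surjection $f:Z\to X$ with $Z\subseteq\RV_r^k$. Assume
that $\Gamma$ is stably embedded. The sets $v(f^{-1}(e))$, for $e\in X$, are then
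uniformly coded in $\eq{\Gamma}$, so there are finitely many of them. Choose a
tuple $\gamma$ in each. Then $X$ is covered by the finitely many sets
$f(Z\cap v^{-1}(\gamma))$. The fibers of $v$ on $\RV_r\setminus\{0\}$ are torsors
under $(\O/\m_r)^\times$, so $X$ is internal to $\O/\m_r$. In the last case of the
statement, $\m_r=\m$.
\end{proof}

\end{document}
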